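\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, fullpage}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\inte}{int}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\from}{\colon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Quasi-Fuchsian surfaces with prescribed boundary and homology class}
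\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K32; Secondary 20H10, 30F40}
\keywords{Quasi-Fuchsian surfaces, hyperbolic $3$-manifolds, integral homology, immersed boundary slopes, combination theorems}

\begin{document}

\begin{abstract}
We prove that in a closed orientable hyperbolic $3$-manifold, every null-homologous link with homotopically nontrivial components bounds a connected immersed quasi-Fuchsian surface. No cover of the link is needed, and one can prescribe the relative homology class, over $\Z$ or $\Z/2$, together with any sufficiently large genus. This answers a question of Liu--Markovi\'c. The result also holds in cusped manifolds, apart from a sign obstruction that occurs only when every component of the link is parabolic. As an application, every slope on a cusp is an immersed boundary slope of multiplicity one.
\end{abstract}

\maketitle
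\tableofcontents

\section{Introduction}

The surface subgroup theorem of Kahn--Markovi\'c~\cite{KM12b} shows that a closed hyperbolic $3$-manifold contains a great many closed immersed quasi-Fuchsian surfaces. In cusped manifolds, such surfaces were found by Masters--Zhang~\cite{MZ08} and Baker--Cooper~\cite{BC15}, and their abundance was established by Cooper--Futer~\cite{CF19} and Kahn--Wright~\cite{KW21}. It is natural to ask which homology classes quasi-Fuchsian surfaces represent, and which curves occur as their boundaries.

These two questions go back to Thurston and Calegari, and Liu--Markovi\'c answered them over the rationals. Let $L$ be a link with homotopically nontrivial components in a closed hyperbolic $3$-manifold $M$. By \cite[Theorem 1.3]{LM15}, every class in $H_2(M,L;\Q)$ has a positive multiple that is represented by a connected quasi-Fuchsian surface. The multiple is not specified, and the boundary of the surface only covers $L$. In \cite[Section 9]{LM15}, they ask whether this theorem extends to other coefficients.

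In this paper, we answer their question for $\Z$ and for $\Z/2$, and we also allow cusps. Throughout, $M=\H^3/\Gamma$ is an orientable complete hyperbolic $3$-manifold of finite volume, and $L\subset M$ is a possibly empty link whose components represent nontrivial elements $\gamma_1,\dots,\gamma_k\in\Gamma$. A \emph{surface spanning} $L$ is a map $(F,\partial F)\to(M,L)$ of a compact connected surface that restricts to a homeomorphism $\partial F\to L$. It is \emph{quasi-Fuchsian} if the induced representation of $\pi_1(F)$ is quasiconformally conjugate to a Fuchsian one; see Section~\ref{subsec:qf}. In particular, it is then $\pi_1$-injective and has no accidental parabolics.

Cusps create one obstruction beyond homology. Fix a lift $\gamma\mapsto\tilde\gamma$ of $\Gamma$ to $\SL(2,\C)$, which exists by \cite{Cul86}. If all the $\gamma_i$ are parabolic, put
\[
\sigma(L)=\prod_{i=1}^k\Bigl(-\frac{\tr\tilde\gamma_i}{2}\Bigr)\in\{\pm1\}.
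\]
This does not depend on the lift when $L$ is null-homologous modulo $2$. If $L$ is empty or has a loxodromic component, put $\sigma(L)=1$. Thus $\sigma(L)=1$ whenever $M$ is closed.

\begin{theorem}\label{main}
Let $M$ and $L$ be as above.
\begin{enumerate}
\item Suppose that $\sigma(L)=1$, that $L$ is oriented, and that $\alpha\in H_2(M,L;\Z)$ satisfies $\partial\alpha=[L]$. Then for every sufficiently large $g$, the class $\alpha$ is represented by an oriented quasi-Fuchsian surface of genus $g$ spanning $L$.
\item Suppose that $\sigma(L)=1$ and that $\alpha\in H_2(M,L;\Z/2)$ satisfies $\partial\alpha=[L]$. Then for every sufficiently large $g$, the class $\alpha$ is represented by a non-orientable quasi-Fuchsian surface with $g$ cross-caps spanning $L$.
\item If $\sigma(L)=-1$, then no quasi-Fuchsian surface spans $L$.
\end{enumerate}
\end{theorem}

The surfaces can be taken to be immersed. If no $\gamma_i$ is parabolic, they are essential subsurfaces of closed quasi-Fuchsian surfaces, which is the meaning of quasi-Fuchsian in \cite{LM15}; see Remark~\ref{rem:closed}.

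The closest earlier results with integer coefficients concern \emph{good} curves, which are long geodesics of nearly equal length and nearly trivial holonomy. In a closed manifold, \cite[Theorem 1.4]{LM15} represents integral classes relative to good curves by panted surfaces that need not be $\pi_1$-injective. Moreover, a good curve bounds a quasi-Fuchsian surface made of good pants exactly when its canonical lift to the frame bundle is null-homologous; see \cite[Section 2]{Liu19}. In a cusped manifold, Sun~\cite[Theorem 3.11]{Sun23} shows that two copies of a null-homologous good multicurve of controlled height bound a possibly disconnected nearly geodesic surface. Theorem~\ref{main} puts no condition on the geometry of $L$. On the other hand, our surfaces are not nearly geodesic.

For the empty link, we obtain the following.

\begin{corollary}\label{cor:closed}
Every class in $H_2(M;\Z)$ is represented by a closed connected oriented quasi-Fuchsian surface of every sufficiently large genus. Every class in $H_2(M;\Z/2)$ is represented by a closed connected quasi-Fuchsian surface of every sufficiently negative Euler characteristic.
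\end{corollary}

In particular, cusped manifolds contain closed quasi-Fuchsian surfaces of odd Euler characteristic. For closed manifolds this is a theorem of Liu~\cite{Liu19}, which answered a question of Agol~\cite{Ago14}. For a link on a cusp torus, we can remove the multiplicity from the theorems of Baker--Cooper~\cite{BC08} and Cooper--Futer~\cite{CF19} on the existence of immersed boundary slopes.

\begin{corollary}\label{cor:slopes}
Let $c$ be a slope on a cusp torus of $M$. There is an orientable quasi-Fuchsian surface whose boundary is mapped homeomorphically onto two disjoint simple closed curves of slope $c$.
\end{corollary}

The key step toward Theorem~\ref{main} is to find a closed surface through a given loxodromic element $\gamma$, rather than a power of it, and to control its limit set. Let $T_\gamma$ be the torus $(\Chat\setminus\Fix\gamma)/\langle\gamma\rangle$.

\begin{theorem}\label{thin}
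Let $\gamma\in\Gamma$ be loxodromic, and let $A\subset T_\gamma$ be an embedded closed annulus whose preimage in $\Chat$ is connected. Then $\gamma$ belongs to a closed quasi-Fuchsian subgroup $G<\Gamma$ such that $\Lambda(G)\setminus\Fix\gamma$ projects into the interior of $A$.
\end{theorem}

Cutting a suitable cover of this surface along $\gamma$ gives a building block that we call a \emph{connector}. To prove Theorem~\ref{main}, we first represent $\alpha$ by a singular surface made of quasi-Fuchsian pants and M\"obius bands. We then insert a null-homologous chain of connectors along each cuff, which makes the surface quasi-Fuchsian without changing its boundary or its homology class. The good pants method enters only through the ubiquity theorem, quoted below as (F1). In particular, we do not use good pants homology.

Several ideas come from earlier work. Cutting and cross-joining surfaces along curves is used in \cite{CLR94,Mas05,KM12a,LM15}. The use of separability to verify the hypotheses of a combination theorem follows Gitik~\cite{Git99} and Baker--Cooper~\cite{BC08}, and closed surfaces are obtained as boundary components of such combinations in \cite{MZ08,BC15,CF19}. Schottky pants, with a parity obstruction to assembling them, appear in the work of Gallo--Kapovich--Marden~\cite{GKM00} on projective structures. The sign $\sigma$ is related to Calegari's observation~\cite{Cal06} that the longitude of a hyperbolic knot has trace $-2$. Finally, Masters~\cite{Mas08} found surface subgroups containing prescribed free subgroups of right-angled reflection groups.

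\vspace{6pt}

\noindent\textbf{Organization.}
Section~\ref{sec:pre} collects the results we quote and proves a combination theorem. Connectors are introduced in Section~\ref{sec:connector}. In Section~\ref{sec:construction}, we build the singular surface and insert the connectors. Theorem~\ref{main} is proved in Section~\ref{sec:proof}, and its applications are given in Section~\ref{sec:app}. Two proofs are postponed: Appendix~\ref{app:thin} proves Theorem~\ref{thin}, and Appendix~\ref{app:qf} shows that the assembled surface is quasi-Fuchsian.

\section{Preliminaries}\label{sec:pre}

In this section, we fix terminology and recall what we need about Kleinian groups.

\subsection{Quasi-Fuchsian surfaces}\label{subsec:qf}

Let $F$ be a compact connected surface with $\chi(F)<0$. A \emph{Fuchsian representation} of $\pi_1(F)$ is the holonomy of a finite area hyperbolic structure in which each boundary component is a closed geodesic or a cusp. We regard it as a representation into $\Isom(\H^2)<\PSL(2,\C)$. A map $f\from F\to M$ is \emph{quasi-Fuchsian} if a quasiconformal homeomorphism of $\Chat$ conjugates some Fuchsian representation to $f_*$. If $F$ is closed and orientable, the image of $f_*$ is then called a \emph{closed quasi-Fuchsian subgroup}.

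We work with maps, since a map spanning $L$ is homotopic to an immersion spanning $L$ by Hirsch's theorem~\cite{Hir59}. Indeed, the only obstruction lies in $H^2(F,\partial F;\Z/2)$. It vanishes for closed $F$, because $TM$ and $TF\oplus\det TF$ are trivial. Otherwise it can be removed by twisting a collar once around a component of $L$.

For $H<\Gamma$, we write $\Lambda(H)$ and $\Omega(H)$ for the limit set and the domain of discontinuity. \emph{Convex cocompact} means geometrically finite without parabolics. We use the following results.

\begin{enumerate}
\item[(F1)] For any two disjoint round circles in $\Chat$, there is a closed quasi-Fuchsian subgroup of $\Gamma$ whose limit set lies between them and separates them \cite{KM12b,CF19,KW21}.
\item[(F2)] A finitely generated subgroup $H<\Gamma$ with $\Omega(H)\neq\varnothing$ is geometrically finite. This follows from tameness \cite{Ago04,CG06} and the covering theorem \cite{Can96}.
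\item[(F3)] If $H,H'<\Gamma$ are convex cocompact, then so is $H\cap H'$, and $\Lambda(H\cap H')=\Lambda(H)\cap\Lambda(H')$ \cite{SS92}.
\item[(F4)] Finitely generated subgroups of surface groups are separable \cite{Sco78}.
\item[(F5)] Let $H,H'$ be torsion-free geometrically finite Kleinian groups with nonempty domains of discontinuity. If an isomorphism $H\to H'$ is induced by an orientation-preserving homeomorphism $\Omega(H)\to\Omega(H')$, then it is induced by a quasiconformal homeomorphism of $\Chat$ \cite[Theorem 8.1]{Mar74}.
\end{enumerate}

We also use the standard fact that a convex cocompact subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two is a closed quasi-Fuchsian subgroup. It is a special case of Lemma~\ref{lem:recognize}.

\subsection{Framings and bands}

Let $\gamma\in\Gamma$ be loxodromic, not necessarily primitive. A \emph{$\gamma$-arc} is a $\gamma$-invariant open arc in $\Chat\setminus\Fix\gamma$ joining the two fixed points. It projects to a simple closed curve in $T_\gamma$. In a coordinate where $\gamma(z)=\lambda z$ with $|\lambda|>1$, the integral of $dz/z$ along the arc from a point to its image is a logarithm $\ell$ of $\lambda$.

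We call a logarithm of $\lambda$ a \emph{framing} of $\gamma$. Every framing is given by some $\gamma$-arc, and two $\gamma$-arcs give the same framing exactly when their images in $T_\gamma$ are isotopic. The framing is unchanged if we conjugate $\gamma$ or replace it by $\gamma^{-1}$. A parabolic element is given the single framing $\ell=0$. In both cases, the \emph{sign} $s\in\{\pm1\}$ of a framed element is defined by
\begin{equation}\label{eq:sign}
\tr\tilde\gamma=-2s\cosh(\ell/2).
\end{equation}
For loxodromic $\gamma$, adding $2\pi i$ to $\ell$ reverses the sign.

A \emph{band} for $\gamma$ is an embedded closed annulus $A\subset T_\gamma$ whose core lifts to a $\gamma$-arc. These are the annuli in Theorem~\ref{thin}. The preimage of $A$, together with $\Fix\gamma$, is a closed Jordan disk $B$. We call $B$ a \emph{lune} for $\gamma$, and the two fixed points its \emph{tips}. We write $\dot B$ for $B$ without its tips. The closure $B^*$ of $\Chat\setminus B$ is again a lune for $\gamma$.

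\begin{lemma}\label{lem:bands}
Two bands for $\gamma$ with the same framing are the ends of a finite sequence of bands in which consecutive terms are disjoint. The number of terms can be chosen to have either parity.
\end{lemma}

\begin{proof}
Choose an isotopy of simple closed curves $c_t$ with the given framing, such that $c_0$ misses the first band and $c_1$ misses the second. Each $c_t$ misses some band, and this band also misses $c_{t'}$ for $t'$ near $t$. Two bands that miss the same curve are both disjoint from a thin band around that curve. Compactness of $[0,1]$ now gives the sequence. To change its parity, insert between two consecutive terms a band disjoint from both.
\end{proof}

\subsection{A combination theorem}

The next proposition is a form of Maskit's combination theorems \cite[Chapter VII]{Mas88}. We give the short proof.

Let $\pi$ be the fundamental group of a finite graph of finitely generated groups, with at least one edge and with infinite cyclic edge groups. Let $T$ be its Bass--Serre tree. Suppose that $\rho\from\pi\to\Gamma$ is injective on vertex groups and maps edge groups to loxodromic groups. Put $H_v=\rho(\pi_v)$ for each vertex $v$ of $T$.

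\begin{proposition}\label{prop:combine}
Suppose that each oriented edge $e$ of $T$ is given a lune $B_e$ for a generator of $\rho(\pi_e)$, with $B_{ge}=\rho(g)B_e$ and $B_{\bar e}=B_e^*$, and that the following hold.
\begin{enumerate}
\item[(a)] At every vertex $v$, the sets $\dot B_e$ for the edges $e$ issuing from $v$ are pairwise disjoint subsets of $\Omega(H_v)$.
\item[(b)] Every edge has an endpoint at which the closed lunes of the issuing edges are pairwise disjoint.
\end{enumerate}
Then $\rho$ is injective, $\rho(\pi)$ is geometrically finite, and every parabolic element of $\rho(\pi)$ lies in some $H_v$. Moreover, the sets
\[
O_v=\Omega(H_v)\setminus\bigcup_{e\text{ issuing from }v}B_e
\]
are nonempty, pairwise disjoint, and contained in $\Omega(\rho(\pi))$.
\end{proposition}

\begin{proof}
By (a), the sets $\dot B_e$ at $v$ project to finitely many disjoint compact annuli in the surface $\Omega(H_v)/H_v$. So $O_v$ is open and nonempty.

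Let $e,e'$ be consecutive edges of a reduced path, meeting at a vertex $w$. By (a), the set $\dot B_{e'}$ misses $\dot B_{\bar e}$. It also misses the tips of $B_{\bar e}$, which lie in $\Lambda(H_w)$. Hence
\begin{equation}\label{eq:nest}
B_{e'}\subset B_e.
\end{equation}
If the closed lunes at $w$ are disjoint, then $B_{e'}\subset\inte B_e$.

Let $v\ne w$ be vertices, and let $e$ and $e'$ be the first and last edges of the path from $v$ to $w$. Then $O_w\subset B_{e'}\subset B_e$, so $O_w\cap O_v=\varnothing$. In particular, $\rho(g)O_v=O_{gv}$ is disjoint from $O_v$ for $g\notin\pi_v$. It follows that $\rho$ is injective and that $O_v\subset\Omega(\rho(\pi))$. By (F2), the group $\rho(\pi)$ is geometrically finite.

Finally, suppose that $g\in\pi$ fixes no vertex. Take an edge $e$ of its axis, pointing in the direction of translation. The path beginning with $e$ and ending with $g^2e$ has at least three edges. So (b) and \eqref{eq:nest} give $\rho(g)^2B_e\subset\inte B_e$. By Brouwer's theorem, $\rho(g)^2$ has one fixed point in $\inte B_e$ and another in $\inte B_e^*$. Thus $\rho(g)$ is not parabolic.
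\end{proof}

\section{The connector}\label{sec:connector}

In this section, we derive our building block from Theorem~\ref{thin}, whose proof is in Appendix~\ref{app:thin}. Fix a loxodromic element $\gamma\in\Gamma$ and a loop in $M$ representing it.

\subsection{A single connector}

\begin{definition}\label{def:connector}
Let $A$ be a band for $\gamma$, with lune $B$. Let $S\to M$ be a closed oriented quasi-Fuchsian surface with group $G\ni\gamma$, such that
\begin{enumerate}
\item $\gamma$ is represented by a nonseparating simple closed curve $c\subset S$;
\item the lunes $gB^*$, for $g\langle\gamma\rangle\in G/\langle\gamma\rangle$, are pairwise disjoint and meet $\Lambda(G)$ only in their tips.
\end{enumerate}
Homotope the map so that $c$ is sent to the chosen loop. The surface $W$ obtained by cutting $S$ along $c$ is a \emph{connector} for $(\gamma,A)$.
\end{definition}

\begin{proposition}\label{prop:connector}
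For every band $A$ and every positive integer $N$, there is a connector $W$ for $(\gamma,A)$ with $\chi(W)$ divisible by $N$.
\end{proposition}

\begin{proof}
Take $G$ from Theorem~\ref{thin}, so that $\dot B^*\subset\Omega(G)$. Let $\beta$ be the axis of $\gamma$ in a Fuchsian model of $G$. Both $\dot B^*$ and $\beta$ are compact modulo $\gamma$. So the elements $g\in G$ with
\[
g\dot B^*\cap\dot B^*\ne\varnothing\quad\text{or}\quad g\beta\cap\beta\ne\varnothing
\]
form finitely many double cosets of $\langle\gamma\rangle$. By (F4), we may replace $G$ by a finite-index subgroup that contains $\gamma$ and misses all of these double cosets except $\langle\gamma\rangle$. Then $\gamma$ is represented by a simple closed geodesic $c$. Distinct translates of $\beta$ have no common endpoint, so condition (2) holds. It continues to hold in every further finite cover to which $c$ lifts.

If $c$ separates, pass to a double cover that is trivial over $c$ and connected over both sides of $c$. Its lifts are then nonseparating. Finally, pass to the cyclic cover of degree $N$ dual to $c$.
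\end{proof}

\subsection{Chains of connectors}

Let $A_1,\dots,A_{2r}$ be bands for $\gamma$, with consecutive terms disjoint. Let $W_i$ be a connector for $(\gamma,A_i)$, cut from a closed surface $S_i$, and let $\overline W_i$ be the same surface with the opposite orientation. Join the surfaces
\[
W_1,\ W_2,\ \overline W_1,\ \overline W_2,\quad W_3,\ W_4,\ \overline W_3,\ \overline W_4,\quad\dots,\quad W_{2r-1},\ W_{2r},\ \overline W_{2r-1},\ \overline W_{2r}
\]
end to end, respecting orientations, by annuli that are collapsed onto the loop $\gamma$. We call the result a \emph{chain} from $A_1$ to $A_{2r}$.

A chain is a connected oriented surface with two boundary components, and adjacent connectors in it have disjoint bands. Its Euler characteristic is $2\sum\chi(W_i)$. Its two boundary loops cancel, so it defines a $2$-cycle in $M$. The class of this cycle is
\begin{equation}\label{eq:null}
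\sum_i\bigl([S_i]-[S_i]\bigr)=0\in H_2(M;\Z).
\end{equation}
By Lemma~\ref{lem:bands} and Proposition~\ref{prop:connector}, any two bands with the same framing are joined by a chain.

\section{Construction of the spanning surface}\label{sec:construction}

In this section, we represent a given class by a surface whose pieces are well behaved, and then insert chains between the pieces.

\subsection{Framed pieces}

\begin{definition}\label{def:piece}
A \emph{framed piece} is a $\pi_1$-injective map $P\to M$ of a compact connected surface, with geometrically finite image group $H$, subject to the following.
\begin{enumerate}
\item Every parabolic element of $H$ is conjugate in $H$ to a power of a boundary component.
\item For each loxodromic boundary component $\gamma$, we are given a $\gamma$-arc in $\Omega(H)$ with stabilizer $\langle\gamma\rangle$. These arcs project to pairwise disjoint simple closed curves in $\Omega(H)/H$, called the \emph{framing curves}.
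\end{enumerate}
Each boundary component of $P$ thus has a framing and a sign.
\end{definition}

Suppose that $P\to M$ is quasi-Fuchsian, with conjugating map $\phi$. Each geodesic boundary component in the Fuchsian model determines an interval of discontinuity on the invariant circle. The images of these intervals under $\phi$ make $P$ a framed piece.

\begin{lemma}\label{lem:sign}
For a quasi-Fuchsian surface framed in this way, the product of the signs of the boundary components is $1$.
\end{lemma}

\begin{proof}
We may assume that $\partial P\ne\varnothing$. Scaling the Beltrami coefficient of $\phi$ gives a path of conjugacies ending at a M\"obius map. Since $\pi_1(P)$ is free, the lift to $\SL(2,\C)$ extends continuously along the corresponding path of representations. The traces and framings vary continuously, and $\cosh(\ell/2)$ never vanishes. So the signs in \eqref{eq:sign} are constant, and we may assume that the representation is Fuchsian and the framings are real.

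Cut $P$ into pants along simple closed geodesics, and give all cuffs their real framings. For any lift of a Fuchsian pants group, the product of the three boundary traces is negative. So the three signs of each pants have product $1$. A two-sided cutting curve contributes the same sign twice. A one-sided cutting curve of length $d$ contributes one cuff, which is the square of a glide reflection. The lift of this square has trace $-2\cosh d$, so its sign is $1$. Multiplying over all the pants proves the lemma.
\end{proof}

The next lemma shows that for suitable pants there is no other restriction on framings.

\begin{lemma}\label{lem:pants}
Let $x,y\in\Gamma$ with $x\ne1$. Suppose that $D^+,D^-\subset\Omega(\langle x\rangle)$ are closed round disks such that all the disks $x^jD^{\pm}$, $j\in\Z$, are pairwise disjoint, and $y(\Chat\setminus D^-)=\inte D^+$. Then $y$ and $yx$ are loxodromic. Any framings of $y,x,(yx)^{-1}$ whose signs have product $1$ are realized by a structure of framed piece on the pants with these cuffs.
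\end{lemma}

\begin{proof}
By Klein's combination theorem \cite[Chapter VII]{Mas88}, the group $H=\langle x,y\rangle$ is the free product $\langle x\rangle*\langle y\rangle$ and is geometrically finite. The surface $\Omega(H)/H$ is obtained from $\Omega(\langle x\rangle)/\langle x\rangle$ by removing the two disks and gluing their boundaries by $y$.

A Fuchsian pants group $H_0=\langle x_0,y_0\rangle$ has the same description, where $x_0$ has the same type as $x$ and the other two cuffs are geodesic. Choose an orientation-preserving homeomorphism $\Omega(\langle x_0\rangle)\to\Omega(\langle x\rangle)$ conjugating $x_0$ to $x$. After an equivariant isotopy, it matches the two pairs of disks and their gluing maps. It then induces an equivariant homeomorphism $\Omega(H_0)\to\Omega(H)$. By (F5), our pants is quasi-Fuchsian, with a conjugating map $\phi$. In particular, $y$ and $yx$ are loxodromic.

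By Lemma~\ref{lem:sign}, the desired framings differ from those given by $\phi$ by $2\pi i$ times an integer vector with even coordinate sum. Here the coordinates are indexed by the loxodromic cuffs, and we write $e_p$ for the standard basis vectors.

Take a simple orthogeodesic in the Fuchsian pants joining geodesic cuffs $p$ and $q$, possibly with $p=q$. Each lift of it extends to a round circle in $\Omega(H_0)$, orthogonal to the invariant circle. These circles are pairwise disjoint, and each meets two intervals of discontinuity, once each. Let $\tau$ be the homeomorphism of $\Omega(H_0)$, commuting with $H_0$, that performs a right Dehn twist along every one of the circles.

Replacing $\phi$ by $\phi\circ\tau^{\pm1}$ on $\Omega(H_0)$ gives a new system of disjoint framing curves. A circle that meets an interval separates the endpoints of that interval. So the twist along it changes the integral of $dz/z$ on the corresponding arc by $2\pi i$, up to a sign that depends only on the direction of twisting. Therefore the vector of framings changes by $\pm2\pi i(e_p+e_q)$, and both signs occur. This operation can be repeated, and the vectors $e_p+e_q$ generate all integer vectors with even sum.
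\end{proof}

For non-orientable surfaces, we need one more piece.

\begin{lemma}\label{lem:mobius}
If $u\in\Gamma$ is loxodromic, then a M\"obius band with core $u$ can be made a framed piece whose boundary $u^2$ has sign $1$.
\end{lemma}

\begin{proof}
Write $u(z)=e^{\ell}z$ with $\operatorname{Re}\ell>0$. The spiral $t\mapsto\exp(t(2\ell+2\pi i))$ is a $u^2$-arc with framing $2\ell+2\pi i$. Its image under $u$ is its image under $z\mapsto-z$, which is disjoint from it. The sign is $1$ because $\tr\tilde u^2=2\cosh\ell=-2\cosh(\ell+\pi i)$.
\end{proof}

\subsection{A singular surface made of framed pieces}

A \emph{framed decomposition} of a map $F\to M$ is a nonempty family of disjoint two-sided simple closed curves in the interior of $F$, with loxodromic images, that cut $F$ into framed pieces. We require that each curve receive the same framing from its two sides. The map need not be $\pi_1$-injective.

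Fix loxodromic generators $u_1,\dots,u_r$ of $\Gamma$. These exist because any $g\in\Gamma$ can be written as $h^{-1}(hg)$, with $h$ a high power of a suitable loxodromic element. Fix a framing of each $u_j$, and put $u=u_1$.

\begin{proposition}\label{prop:singular}
Let $L$ and $\alpha$ be as in part (1) or (2) of Theorem~\ref{main}. Let $m$ be sufficiently large, with $m\equiv k\pmod 2$ in case (1). Then $\alpha$ is represented by a surface $F_m$ spanning $L$, oriented in case (1) and non-orientable in case (2), with $\chi(F_m)=-m$. It has a framed decomposition, and one curve of this decomposition is $u$ with its fixed framing.
\end{proposition}

\begin{proof}
Homology is taken with coefficients in $R=\Z$ in case (1), and in $R=\Z/2$ in case (2).

{\bf Step I.} We represent $\alpha$ by a relation in $\Gamma$. Let $X\subset M\setminus L$ be an embedded wedge of circles representing $u_1,\dots,u_r$. Join its vertex to each component of $L$ by an arc, to obtain an embedded graph $Y\supset X\cup L$. We take $\gamma_i$ to be the resulting based loop around the $i$-th component. Since $H_2(Y,L)=0$, the map $H_2(M,L)\to H_2(M,Y)$ is injective. So it suffices to realize the image of $\alpha$ in $H_2(M,Y)$.

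For each $i$, choose a singular disk $\Delta_i$ bounded by $\gamma_iw_i$, where $w_i$ is a word in the $u_j^{\pm1}$. The class $\alpha-\sum[\Delta_i]$ has zero boundary in $H_1(Y,X)$, so it comes from $H_2(M,X)$. The pair $(M,X)$ is $1$-connected. By the relative Hurewicz theorem and the universal coefficient theorem, the map $\pi_2(M,X)\to H_2(M,X)$ is onto. Thus this class is represented by a disk $\Delta_0$ bounded by a word $w_0$ in the $u_j^{\pm1}$.

Joining these disks, we represent $\alpha$ by one disk $\Delta$ with boundary word $\gamma_1w_1\cdots\gamma_kw_kw_0$. Since $\partial\alpha=[L]$, the exponent sum of each $u_j$ is zero in $R$.

Append to this word at least one copy of the two letters $u,u^{-1}$. In case (2), also append at least one copy of the three letters $u^2,u^{-1},u^{-1}$, where $u^2$ counts as a single letter. This does not change $[\Delta]\in H_2(M,Y)$. We obtain a relation
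\[
x_1x_2\cdots x_m=1,
\]
where $m$ is any integer allowed in the statement. The letters $u_j^{\pm1}$ can be grouped into pairs with the same index $j$. In case (1), we do this so that the two letters of each pair are inverse to each other.

{\bf Step II.} We choose the pants. Put $p_0=1$ and $p_a=x_1\cdots x_a$. Consider the pairs $(z^+,z^-)\in\Chat\times\Chat$ such that, for each $1\le a\le m$, the points $z^+$ and $p_{a-1}^{-1}z^-$ lie in distinct $\langle x_a\rangle$-orbits of $\Omega(\langle x_a\rangle)$. They form a nonempty open set. Pairs of fixed points of loxodromic elements of $\Gamma$ are dense in $\Chat\times\Chat$. So this set contains the pair of attracting and repelling points of some loxodromic $h\in\Gamma$.

Put $t=h^n$ and $t_a=tp_a$. For large $n$, the element $t_{a-1}$ maps the complement of a small disk about $p_{a-1}^{-1}z^-$ into a small disk about $z^+$. Hence Lemma~\ref{lem:pants} applies to $x=x_a$ and $y=t_{a-1}$ for every $a$. Let $P_a$ be the corresponding pants, with cuffs $t_{a-1},x_a,t_a^{-1}$.

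{\bf Step III.} We glue the pants. Represent $t$ by a loop in $X$, and map each $P_a$ into $Y$ using the words above. Glue $P_a$ to $P_{a+1}$ along $t_a$ for $1\le a<m$. The remaining cuffs $t_0$ and $t_m$ are the loops $t$ and $tx_1\cdots x_m$. Join them by the homotopy that $\Delta$ provides, and regard this annulus as part of $P_m$. The result is an oriented torus with $m$ holes, bounded by $x_1,\dots,x_m$.

Glue together the holes of each pair of letters. Cap each hole labelled $u^2$ by a M\"obius band mapped into $X$. Only the holes $\gamma_1,\dots,\gamma_k$ remain, and a homotopy within $Y$ moves them onto $L$. This is the surface $F_m$. It has Euler characteristic $-m$, and it is oriented in case (1) and non-orientable in case (2). Everything except the disk $\Delta$ is mapped into $Y$, so $F_m$ represents $[\Delta]=\alpha$.

{\bf Step IV.} We choose framings. Give each letter $u_j^{\pm1}$ the fixed framing of $u_j$, and each letter $u^2$ the framing from Lemma~\ref{lem:mobius}. Since $\sigma(L)=1$, we can frame $\gamma_1,\dots,\gamma_k$ so that their signs have product $1$. Then $\prod_a s(x_a)=1$.

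Frame $t_0=t_m$ arbitrarily. For $1\le a<m$, choose in turn a framing of $t_a$ with $s(t_a)=s(t_{a-1})s(x_a)$. The same equation then holds for $a=m$. By Lemma~\ref{lem:pants}, each $P_a$ is a framed piece with the chosen framings. This is a framed decomposition of $F_m$, and it includes a curve $u$ by Step I.
\end{proof}

\subsection{Inserting the connectors}\label{subsec:insert}

Let $F_0\to M$ be a compact connected surface with a framed decomposition. For each piece, choose pairwise disjoint closed annular neighborhoods of its framing curves. A curve of the decomposition, mapped to a loop $\gamma$, then receives a band in $T_\gamma$ from each side. The two bands have the same framing.

Cut $F_0$ along each curve, and insert any chain from one of its two bands to the other, with each end attached to the side that supplied its band. If $F_0$ is oriented, we use a chain whose orientation is compatible with it; this is possible because reversing all connectors of a chain gives another chain. We say that the resulting surface $F\to M$ is obtained from $F_0$ by \emph{inserting chains}. It is connected and has the same boundary as $F_0$. It is orientable exactly when $F_0$ is. By \eqref{eq:null}, it has the same relative homology class as $F_0$.

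\begin{theorem}\label{assembled}
Every surface obtained by inserting chains is quasi-Fuchsian.
\end{theorem}

We prove this theorem in Appendix~\ref{app:qf}.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Proposition~\ref{prop:singular} and Theorem~\ref{assembled} already give a quasi-Fuchsian surface in the required class. It remains to control its genus and to prove the obstruction.

\begin{proof}[Proof of Theorem~\ref{main}]
We treat parts (1) and (2) together. Choose disjoint bands $A,A'$ for $u$ with its fixed framing, and connectors $W,W'$ for them. Put
\[
N=-2\chi(W)-2\chi(W').
\]
Let $F_m$ be a surface from Proposition~\ref{prop:singular}. By Lemma~\ref{lem:bands}, the sequence of bands at its distinguished curve $u$ can be chosen to contain $A,A'$ in positions $2i-1,2i$ for some $i$. We may repeat this pair any number $j\ge1$ of times. Use the connectors $W,W'$ for these terms. For all other terms, and at all other curves, use connectors from Proposition~\ref{prop:connector} with Euler characteristic divisible by $N$.

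By Theorem~\ref{assembled}, inserting these chains gives a quasi-Fuchsian surface $F$ that spans $L$ and represents $\alpha$. It satisfies
\[
-\chi(F)=m+N(a_m+j),
\]
where the integer $a_m$ does not depend on $j$. In case (2), finitely many choices of $m$ cover all residue classes modulo $N$. In case (1), they cover all residue classes with the parity of $k$. Letting $j$ vary gives every sufficiently large number of cross-caps in case (2), and every sufficiently large genus in case (1).

For part (3), suppose that all the $\gamma_i$ are parabolic and that a quasi-Fuchsian surface spans $L$. By \eqref{eq:sign}, the sign of $\gamma_i$ is $-\tr\tilde\gamma_i/2$. So Lemma~\ref{lem:sign} gives $\sigma(L)=1$.
\end{proof}

\begin{remark}\label{rem:closed}
Let $F\to M$ be quasi-Fuchsian, with nonempty boundary and no parabolics. Then $F$ is a framed piece, so $\partial F$ is a framed decomposition of the double of $F$. Inserting chains gives a closed quasi-Fuchsian surface that contains $F$ as an essential subsurface.
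\end{remark}

\section{Applications to homology classes and boundary slopes}\label{sec:app}

Corollary~\ref{cor:closed} is the case $L=\varnothing$ of Theorem~\ref{main}. We next record the integral form of \cite[Theorem 1.3]{LM15}, in which $\partial\alpha$ is arbitrary.

\begin{corollary}
If $M$ is closed, then every $\alpha\in H_2(M,L;\Z)$ is represented by a connected oriented quasi-Fuchsian surface $(F,\partial F)\to(M,L)$ that maps each boundary component homeomorphically to a component of $L$.
\end{corollary}

\begin{proof}
Write $\partial\alpha=\sum n_i[L_i]$, where the $L_i$ are the oriented components of $L$. In a tubular neighborhood $V$ of $L$, let $L'$ consist of $|n_i|$ parallel copies of each $L_i$, oriented according to the sign of $n_i$. Then $[L']=\partial\alpha$ in $H_1(V)$. So $\alpha\in H_2(M,L)=H_2(M,V)$ is the image of a class $\alpha'\in H_2(M,L')$ with $\partial\alpha'=[L']$. Apply Theorem~\ref{main} to $\alpha'$, and collapse $V$ onto $L$.
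\end{proof}

For a knot, Theorem~\ref{main} has the following algebraic consequence.

\begin{corollary}
Let $\gamma\in[\Gamma,\Gamma]$ be loxodromic. For every sufficiently large $g$, we can write $\gamma=[a_1,b_1]\cdots[a_g,b_g]$, where $a_1,b_1,\dots,a_g,b_g\in\Gamma$ freely generate a convex cocompact group.
\end{corollary}

\begin{proof}
Apply part (1) to a knot representing $\gamma$. Take standard generators of the fundamental group of the spanning surface, and conjugate them if necessary.
\end{proof}

We now turn to boundary slopes. Hatcher~\cite{Hat82} proved that a one-cusped manifold has only finitely many boundary slopes of embedded essential surfaces. Oertel~\cite{Oer97} and Maher~\cite{Mah99} found manifolds in which all slopes occur for immersed surfaces. For general cusped manifolds, every slope has a \emph{multiple} that occurs, by Baker--Cooper~\cite[Theorem 9.4]{BC08} and Przytycki--Wise~\cite[Proposition 4.6]{PW18}. Cooper--Futer~\cite[Theorem 1.2]{CF19} showed that these surfaces can be chosen to be quasi-Fuchsian. Corollary~\ref{cor:slopes} says that the slope itself occurs.

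\begin{proof}[Proof of Corollary~\ref{cor:slopes}]
Let $L$ be the oriented boundary of an annulus of slope $c$ in the cusp torus, and let $\alpha$ be the class of this annulus. The two components represent inverse parabolic elements, whose lifts have the same trace. Hence $\sigma(L)=1$, and Theorem~\ref{main}(1) applies.
\end{proof}

These surfaces are also boundary-incompressible, because distinct elevations of their boundary components have distinct parabolic fixed points.

\begin{remark}
Part (3) of Theorem~\ref{main} is not vacuous. Let $\lambda$ be the longitude of a hyperbolic knot in $S^3$. A knot $L$ in its complement that represents $\lambda^2$ is null-homologous. Since $\tr\tilde\lambda^2=2$, we have $\sigma(L)=-1$. So $L$ bounds no quasi-Fuchsian surface, although the union of two curves representing $\lambda$ does.
\end{remark}

\appendix

\section{Closed surfaces with limit set in a band}\label{app:thin}

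In this section, we prove Theorem~\ref{thin}. We place a $\gamma$-periodic sequence of small limit circles along the band, and combine finite-index subgroups of their groups with $\gamma$. The required surface is a boundary component of the resulting Kleinian manifold.

\subsection{Wide collars}

Let $G$ be a closed quasi-Fuchsian subgroup. Using a Fuchsian model, we let $G$ act on $\H^2$ and identify $\Lambda(G)$ with $\partial\H^2$. Let $E<G$ be a finitely generated noncyclic subgroup of infinite index, and let $C\subset\H^2$ be the convex hull of $\Lambda(E)$.

The components of $\Lambda(G)\setminus\Lambda(E)$ are the \emph{gaps} of $E$. They fall into finitely many $E$-orbits. Each gap $I$ has an infinite cyclic stabilizer $E_I<E$, and faces a boundary geodesic $\beta_I$ of $C$.

\begin{lemma}\label{lem:collar}
Suppose that each gap $I$ is given, $E$-equivariantly, a lune $B_I$ for a generator of $E_I$, with $I\subset\inte B_I$. Then there is a finite-index subgroup $G'<G$ containing $E$ with the following properties.
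\begin{enumerate}
\item The sets $gC$, for $gE\in G'/E$, are pairwise disjoint.
\item Let $V$ be a component of $\H^2\setminus G'C$, with stabilizer $G'_V$. The lunes $gB_I^*$ associated to the boundary geodesics $g\beta_I$ of $V$ are pairwise disjoint, and they meet $\Lambda(G'_V)$ only in their tips.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix two gaps $I,J$. Consider the elements $g\in G$ for which $g\beta_J$ lies on the side of $\beta_I$ facing $I$, and $\beta_I$ lies on the side of $g\beta_J$ facing $gJ$. We claim that $B_I^*\cap gB_J^*=\varnothing$ once $d(\beta_I,g\beta_J)$ is large enough.

Otherwise, take counterexamples $g_n$ for which the distance tends to infinity. Let $[p_n,g_nq_n]$ be the common perpendicular, with $p_n\in\beta_I$ and $q_n\in\beta_J$. Multiplying $g_n$ on the left by an element of $E_I$ and on the right by an element of $E_J$, we may assume that $p_n$ and $q_n$ are bounded. Along a subsequence, $g_nq_n$ converges to a point $x\in I$, and $g_n^{-1}p_n$ converges to a point $y\in J$.

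It follows that $g_n\to x$ uniformly on compact subsets of $\Chat\setminus\{y\}$. Indeed, this holds in the Fuchsian model and is preserved by conjugacy. Since $y\notin B_J^*$ and $x\notin B_I^*$, the lunes $B_I^*$ and $g_nB_J^*$ are eventually disjoint. This proves the claim.

There are finitely many orbits of gaps, so one distance $d_0>0$ works for all $I,J$. Since $C/E$ is compact, the elements $g$ with $d(C,gC)\le d_0$ form finitely many double cosets of $E$. By (F4), there is a finite-index subgroup $G'\supset E$ missing all of them except $E$. This gives (1).

Distinct boundary geodesics of $V$ belong to distinct translates of $C$, because these translates are convex. They are therefore more than $d_0$ apart, and the claim shows that their lunes are disjoint. Finally, for each boundary geodesic $g\beta_I$ of $V$, the set $\Lambda(G'_V)$ lies in the closure of $gI$. This closure meets $gB_I^*$ only in its tips.
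\end{proof}

\subsection{The proof of Theorem \ref{thin}}

\begin{proof}[Proof of Theorem~\ref{thin}]
Let $B$ be the lune of $A$. Put $U=\inte B$ and $Z=\dot B^*$, so that $\Chat$ is the disjoint union of $U$, $Z$ and $\Fix\gamma$. The set $Z$ is connected, $\gamma$-invariant, and compact modulo $\gamma$.

{\bf Step I.} We find an integer $n\ge3$ and closed quasi-Fuchsian subgroups $G_i<\Gamma$, $i\in\Z$, with limit sets $\Lambda_i\subset U$, such that
\begin{equation}\label{eq:chain}
G_{i+n}=\gamma G_i\gamma^{-1},\qquad \Lambda_i\cap\Lambda_j\ne\varnothing\iff|i-j|\le1.
\end{equation}

Write $\gamma(z)=\lambda z$, and choose a smooth $\gamma$-arc in $U$. Place points $z_i$ along it, with $z_{i+n}=\gamma z_i$, at equal spacing $\delta$ in the invariant metric $|dz|/|z|$. Consider the round circles with center $z_i$ and radius $\frac34\delta|z_i|$. For large $n$, they lie in $U$, consecutive circles cross transversally, and all other pairs bound disjoint disks. Apply (F1) in thin annuli around the first $n$ circles, and translate by the powers of $\gamma$. If the annuli are thin enough, the limit sets satisfy \eqref{eq:chain}.

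{\bf Step II.} We combine $\gamma$ with the intersections of consecutive groups. By (F3), the group $J_i=G_{i-1}\cap G_i$ is convex cocompact, with limit set $\Lambda_{i-1}\cap\Lambda_i$. This set is nonempty and misses $\Lambda_j$ for $j\ne i-1,i$. In particular, it is a proper subset of $\Lambda_i$. So $J_i$ is a nontrivial finitely generated free group.

Choose open neighborhoods $U_i$ of $\Lambda(J_i)$, with $U_{i+n}=\gamma U_i$, whose closures are pairwise disjoint compact subsets of $U$. We also require that
\begin{equation}\label{eq:U}
U_i\cap\Lambda_j=\varnothing\quad\text{unless } i\in\{j,j+1\}.
\end{equation}
The set $\Chat\setminus U_i$ is a compact subset of $\Omega(J_i)$, so it meets only finitely many of its $J_i$-translates. By residual finiteness, there are finite-index subgroups $K_i<J_i$, with $K_{i+n}=\gamma K_i\gamma^{-1}$, whose nontrivial elements map $\Chat\setminus U_i$ into $U_i$.

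Let $H_0$ be generated by all the $K_i$. If $w$ is a nonempty reduced word in these groups, with first letter in $K_a$ and last letter in $K_b$, then
\begin{equation}\label{eq:pingpong}
w(\Chat\setminus U_b)\subset U_a.
\end{equation}
Thus $H_0$ is the free product of the $K_i$. Put $H=\langle\gamma,K_1,\dots,K_n\rangle$. Every element of $H$ has the form $w\gamma^m$ with $w\in H_0$.

The set $Z$ has a $\gamma$-invariant open neighborhood in $\Chat\setminus\Fix\gamma$ that misses all the $U_i$. By \eqref{eq:pingpong}, every $w\gamma^m$ with $w\ne1$ moves this neighborhood off itself. Hence $Z\subset\Omega(H)$.

We check that $H$ has no parabolics. Put $X_i=U_i$ for $1\le i\le n$, and let $X_0$ be the union of the remaining $U_i$. These sets have pairwise disjoint closures. They are ping-pong sets for the groups $\langle\gamma\rangle,K_1,\dots,K_n$, which we index by $0,1,\dots,n$. Let $h$ be a cyclically reduced word of length at least two in these groups, with first letter of index $a$ and last letter of index $b\ne a$. Then $hX_a\subset X_a$ and $h^{-1}X_b\subset X_b$. If $h$ were parabolic, its fixed point would lie in the closures of both $X_a$ and $X_b$. Since the factors contain no parabolics either, $H$ is convex cocompact by (F2).

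{\bf Step III.} We determine how the circles $\Lambda_i$ lie with respect to $H$. Put
\[
E_i=\langle K_i,K_{i+1}\rangle<G_i.
\]
This is a noncyclic free group, so it has infinite index in $G_i$. We claim that for $w\in H_0$,
\begin{equation}\label{eq:claim}
w\Lambda_j\cap\Lambda_i\ne\varnothing\quad\Longrightarrow\quad w\in E_iE_j\ \text{ and }\ |i-j|\le1.
\end{equation}
Let $w'$ be a shortest reduced word in $E_iwE_j$. Then $w'\Lambda_j$ also meets $\Lambda_i$. Suppose that $w'\ne1$. Its first letter lies in some $K_a$ with $a\ne i,i+1$, and its last letter lies in some $K_b$ with $b\ne j,j+1$. By \eqref{eq:U} and \eqref{eq:pingpong}, the set $w'\Lambda_j$ lies in $U_a$, which misses $\Lambda_i$. So $w'=1$, and the claim follows from \eqref{eq:chain}. We now make three observations.

First, $H\cap G_i=E_i$. Indeed, if $w\gamma^m\in G_i$, then $w\Lambda_{i+mn}=\Lambda_i$. So \eqref{eq:claim} gives $m=0$ and $w\in E_i$. By (F3), we have $\Lambda(H)\cap\Lambda_i=\Lambda(E_i)$. Thus the gaps of $E_i$ in $\Lambda_i$ lie in $\Omega(H)$.

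Second, let $1\le i,j\le n$, and suppose that $w\gamma^m$ maps a point of a gap of $E_j$ to a point $x$ in a gap of $E_i$. Put $j'=j+mn$. By \eqref{eq:claim}, we have $w=ee'$ with $e\in E_i$ and $e'\in E_{j'}$. Hence $e^{-1}x\in\Lambda_{j'}\cap\Lambda_i$. If $j'\ne i$, this intersection is $\Lambda(K_i)$ or $\Lambda(K_{i+1})$. These lie in $\Lambda(E_i)$, which is impossible since $e^{-1}x$ is in a gap. So $j=i$, $m=0$ and $w\in E_i$. Therefore the gaps of $E_1,\dots,E_n$ project to finitely many disjoint simple closed curves in $\Omega(H)/H$, one for each $E_i$-orbit of gaps. Also, the stabilizer in $H$ of a gap of $E_i$ lies in $E_i$.

Third, every $H$-translate of a circle $\Lambda_j$ lies in $U$. To see this for $w\Lambda_j$, remove from the right end of $w$ all letters belonging to $E_j$. Either nothing remains, or \eqref{eq:pingpong} places $w\Lambda_j$ in some $U_a$. Consequently, the curves just described miss the image of $Z$ in $\Omega(H)/H$, which is compact.

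{\bf Step IV.} We attach the rest of the surfaces. Choose disjoint closed annular neighborhoods of these curves that miss the image of $Z$. They determine a lune $B_I$ around each gap $I$. For $1\le i\le n$, let $G_i'\supset E_i$ be given by Lemma~\ref{lem:collar}.

Let $\pi$ be obtained by amalgamating $H$ with each $G_i'$ along $E_i$, and let $\rho\from\pi\to\Gamma$ be the natural map. By Lemma~\ref{lem:collar}(1), the convex core of $\H^2/E_i$ embeds in the closed surface $\H^2/G_i'$. So $\pi$ is the fundamental group of a graph of groups with cyclic edge groups. One vertex group is $H$, and the others are the groups of the complementary subsurfaces of these cores. Every edge joins $H$ to one of the others.

In the Bass--Serre tree, the edges issuing from the vertex $v$ with group $H$ correspond to the $H$-translates of the gaps. Assign to them the translates of the lunes $B_I$, and extend equivariantly. Condition (a) of Proposition~\ref{prop:combine} holds at $v$ by Step III. At the other type of vertex, Lemma~\ref{lem:collar}(2) gives condition (a) and the disjointness required in (b). No vertex group contains a parabolic. Hence
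\[
\widehat H=\rho(\pi)=\langle\gamma,G_1',\dots,G_n'\rangle
\]
is convex cocompact, and $Z\subset O_v\subset\Omega(\widehat H)$.

{\bf Step V.} We pass to a boundary component. By \eqref{eq:chain}, the set $\Xi=\bigcup_{i\in\Z}\Lambda_i$ is connected. It lies in $\Lambda(\widehat H)$. The element $\gamma$ preserves $\Xi$, and each $G_i'$ preserves $\Lambda_i\subset\Xi$. So the union of the $\widehat H$-translates of $\Xi$ is connected. Its closure is $\Lambda(\widehat H)$, which is therefore connected.

Let $\Omega_0$ be the component of $\Omega(\widehat H)$ containing $Z$, and let $G$ be its stabilizer in $\widehat H$. Then $\gamma\in G$. The domain $\Omega_0$ is simply connected, and $\Omega_0/G$ is a component of the compact surface $\Omega(\widehat H)/\widehat H$. So $G$ is the fundamental group of a closed orientable surface of genus at least two. It has no parabolics, so it is convex cocompact by (F2), and hence a closed quasi-Fuchsian subgroup. Finally,
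\[
\Lambda(G)\subset\Lambda(\widehat H)\subset\Chat\setminus Z=U\cup\Fix\gamma. \qedhere
\]
\end{proof}

\section{The assembled surface is quasi-Fuchsian}\label{app:qf}

In this section, we prove Theorem~\ref{assembled}. We start with a standard criterion, whose proof we include for completeness.

\begin{lemma}\label{lem:recognize}
A framed piece $F\to M$ with $\chi(F)<0$ is quasi-Fuchsian.
\end{lemma}

\begin{proof}
Let $H$ be its group. Remove standard neighborhoods of the cusps, all of rank one, from $(\H^3\cup\Omega(H))/H$. This gives a compact orientable irreducible $3$-manifold $Q$. Each cusp leaves an annulus in $\partial Q$. By Definition~\ref{def:piece}(1), these annuli correspond to the parabolic boundary components of $F$. Together with neighborhoods of the framing curves, they form a disjoint union of annuli $\mathcal A\subset\partial Q$, and there is a homotopy equivalence of pairs $(F,\partial F)\to(Q,\mathcal A)$.

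Double $Q$ along $\mathcal A$, or keep $Q$ itself if $F$ is closed. The result is a compact orientable irreducible $3$-manifold whose fundamental group is that of a closed hyperbolic surface. It is therefore an $I$-bundle \cite[Theorem 10.6]{Hem76}. The annuli $\mathcal A$ are incompressible and not boundary-parallel in it, so they are vertical after an isotopy \cite[Section 3]{Wal68}. Thus $Q$ is an $I$-bundle over a compact surface $F'$, with vertical boundary $\mathcal A$. The homotopy equivalence $(F,\partial F)\to(F',\partial F')$ is homotopic to a homeomorphism. Since $Q$ is orientable, it is the orientation $I$-bundle of $F$.

The same description holds for a Fuchsian representation with the same parabolic boundary components. So the two manifold pairs are homeomorphic by a map inducing the given isomorphism of groups. After composing with the reflection in the fibers if necessary, this map preserves orientation. It induces an equivariant orientation-preserving homeomorphism of the domains of discontinuity, and (F5) applies.
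\end{proof}

\begin{proof}[Proof of Theorem~\ref{assembled}]
Let $f\from F\to M$ be obtained from $F_0$ by inserting chains. The boundary curves of the connectors cut $F$ into connectors, annuli and the framed pieces of $F_0$. This expresses $\pi_1(F)$ as the fundamental group of a graph of groups with cyclic edge groups. The map $f_*$ is injective on each vertex group, and every edge has a connector at exactly one end.

An edge of the Bass--Serre tree is an elevation of a boundary curve of some connector, say for $(\gamma,A)$. The lift of $f$ to universal covers sends it to an elevation of the loop $\gamma$, which corresponds to a coset $g\langle\gamma\rangle\in\Gamma/\langle\gamma\rangle$. Let $B$ be the lune of $A$. Assign to the edge the lune $gB^*$ when it is oriented away from the connector, and $gB$ when it is oriented toward the connector. We check the hypotheses of Proposition~\ref{prop:combine} at the three types of vertex.

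At a connector cut from a closed surface with group $G$, the cosets of the issuing edges are distinct and lie in a single left coset of $G$. By Definition~\ref{def:connector}(2), their lunes are pairwise disjoint and meet the limit set of the vertex group only in their tips. This gives (a) at these vertices, and it gives (b) for every edge.

At an annulus, the vertex group is $g\langle\gamma\rangle g^{-1}$, and there are two issuing edges. Their lunes come from the bands of two adjacent connectors. These bands are disjoint, so (a) holds.

At a framed piece, the lunes without their tips are the lifts of the disjoint annuli chosen in Section~\ref{subsec:insert}. So (a) holds here as well.

By Proposition~\ref{prop:combine}, the map $f_*$ is injective and its image $H$ is geometrically finite. Every parabolic element of $H$ lies in a vertex group, so it is conjugate to a power of a parabolic boundary component of a framed piece. Such a component belongs to $\partial F$, since the curves of the decomposition are loxodromic.

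Each loxodromic component of $\partial F$ belongs to a framed piece, say with vertex $v$. Its framing curve misses the annuli used for gluing, so it lies in $O_v/H_v$. By the last assertion of Proposition~\ref{prop:combine}, the surfaces $O_v/H_v$ for the different pieces embed disjointly in $\Omega(H)/H$. These curves therefore make $F$ itself a framed piece. Since $F$ contains a connector, $\chi(F)<0$, and Lemma~\ref{lem:recognize} shows that $f$ is quasi-Fuchsian.
\end{proof}

\begin{thebibliography}{GKM00}

\bibitem[Ago04]{Ago04} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[Ago14]{Ago14} I. Agol, \emph{Virtual properties of 3-manifolds}, Proceedings of the International Congress of Mathematicians, Seoul 2014, Vol. I, 141--170.

\bibitem[BC08]{BC08} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1} (2008), 603--642.

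\bibitem[BC15]{BC15} M. Baker and D. Cooper, \emph{Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. \textbf{15} (2015), 1199--1228.

\bibitem[Cal06]{Cal06} D. Calegari, \emph{Real places and torus bundles}, Geom. Dedicata \textbf{118} (2006), 209--227.

\bibitem[CG06]{CG06} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 385--446.

\bibitem[Can96]{Can96} R. D. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996), 751--778.

\bibitem[CF19]{CF19} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.

\bibitem[CLR94]{CLR94} D. Cooper, D. D. Long, and A. W. Reid, \emph{Bundles and finite foliations}, Invent. Math. \textbf{118} (1994), 255--283.

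\bibitem[Cul86]{Cul86} M. Culler, \emph{Lifting representations to covering groups}, Adv. Math. \textbf{59} (1986), 64--70.

\bibitem[GKM00]{GKM00} D. Gallo, M. Kapovich, and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. (2) \textbf{151} (2000), 625--704.

\bibitem[Git99]{Git99} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999), 65--72.

\bibitem[Hat82]{Hat82} A. E. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. \textbf{99} (1982), 373--377.

\bibitem[Hem76]{Hem76} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[Hir59]{Hir59} M. W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.

\bibitem[KM12a]{KM12a} J. Kahn and V. Markovi\'c, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. \textbf{16} (2012), 601--624.

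\bibitem[KM12b]{KM12b} J. Kahn and V. Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. (2) \textbf{175} (2012), 1127--1190.

\bibitem[KW21]{KW21} J. Kahn and A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. \textbf{170} (2021), 503--573.

\bibitem[Liu19]{Liu19} Y. Liu, \emph{Immersing quasi-Fuchsian surfaces of odd Euler characteristic in closed hyperbolic 3-manifolds}, J. Differential Geom. \textbf{111} (2019), 457--493.

\bibitem[LM15]{LM15} Y. Liu and V. Markovi\'c, \emph{Homology of curves and surfaces in closed hyperbolic 3-manifolds}, Duke Math. J. \textbf{164} (2015), 2723--2808.

\bibitem[Mah99]{Mah99} J. Maher, \emph{Virtually embedded boundary slopes}, Topology Appl. \textbf{95} (1999), 63--74.

\bibitem[Mar74]{Mar74} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. (2) \textbf{99} (1974), 383--462.

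\bibitem[Mas88]{Mas88} B. Maskit, \emph{Kleinian groups}, Grundlehren Math. Wiss. 287, Springer, 1988.

\bibitem[Mas05]{Mas05} J. D. Masters, \emph{Counting immersed surfaces in hyperbolic 3-manifolds}, Algebr. Geom. Topol. \textbf{5} (2005), 835--864.

\bibitem[Mas08]{Mas08} J. D. Masters, \emph{Kleinian groups with ubiquitous surface subgroups}, Groups Geom. Dyn. \textbf{2} (2008), 263--269.

\bibitem[MZ08]{MZ08} J. D. Masters and X. Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. \textbf{12} (2008), 2095--2171.

\bibitem[Oer97]{Oer97} U. Oertel, \emph{Boundaries of $\pi_1$-injective surfaces}, Topology Appl. \textbf{78} (1997), 215--234.

\bibitem[PW18]{PW18} P. Przytycki and D. T. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. \textbf{31} (2018), 319--347.

\bibitem[Sco78]{Sco78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

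\bibitem[Sun23]{Sun23} H. Sun, \emph{Virtual domination of 3-manifolds II}, J. Lond. Math. Soc. (2) \textbf{108} (2023), 869--915.

\bibitem[SS92]{SS92} P. Susskind and G. A. Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. \textbf{114} (1992), 233--250.

\bibitem[Wal68]{Wal68} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. (2) \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
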